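\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Sal}{Sal}
\DeclareMathOperator{\PH}{PH}

\title{Virtually Compact Special Groups and Coxeter Groups\\
are Conjugacy Separable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every virtually compact special group is hereditarily
conjugacy separable, for tuples as well as for elements. We deduce the same
for all finitely generated Coxeter groups. This answers questions of
Minasyan--Zalesskii and Caprace--Minasyan.
\end{abstract}

\section{Introduction}

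A group $G$ is called conjugacy separable if any two elements that are
conjugate in every finite quotient of $G$ are conjugate in $G$. By Mal'cev
\cite{M}, a finitely presented group with this property has solvable
conjugacy problem. The property passes neither to overgroups \cite{Go} nor to
subgroups \cite{MM} of finite index, and $G$ is called hereditarily conjugacy
separable if all its subgroups of finite index have it. Chagas and Zalesskii
\cite{CZ08} proved that a group commensurable with a Euclidean Bianchi group is
conjugacy separable, provided it is torsion free and does not contain the
Klein bottle group. Conjugacy separability was later established for all
Bianchi groups \cite{CZ10} and for fundamental groups of compact orientable
$3$-manifolds \cite{HWZ}.

By the work of Wise \cite{W} and Agol \cite{A}, all lattices in
$PGL_2(\mathbb C)$ are virtually compact special: some subgroup of finite index
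is the fundamental group of a compact special cube complex in the sense of
Haglund and Wise \cite{HW08}. Minasyan \cite{Mi} showed that a virtually compact
special group has a hereditarily conjugacy separable subgroup of finite index.
Minasyan and Zalesskii \cite{MZ} raised the question whether the group itself
is conjugacy separable, and proved this for hyperbolic groups. For the toral
relatively hyperbolic case see \cite{CRZ} and \cite{BZ}. These arguments need
control of the centralizers of torsion elements, which is supplied by
(relative) hyperbolicity.

In this article we answer the question in general: {\it every virtually compact
special group $G$ is hereditarily conjugacy separable}. In fact two finite
tuples of elements of $G$ that are simultaneously conjugate in every finite
quotient are simultaneously conjugate in $G$ (Theorem \ref{main}). We assume
nothing about torsion or hyperbolicity, and $G$ itself need not act cocompactly
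on a cube complex. The theorem also separates the conjugacy classes of all
finite subgroups of $G$. This was known for finite $p$-subgroups and, in the
toral relatively hyperbolic case, for finite solvable subgroups \cite{BZ}.

Caprace and Minasyan \cite{CM} asked whether every finitely generated Coxeter
group is conjugacy separable. They proved it for even Coxeter groups without
$(4,4,2)$-triangles, and the hyperbolic case is in \cite{MZ}. We show that every
finitely generated Coxeter group is a retract of a virtually compact special
group. Hence {\it all finitely generated Coxeter groups are hereditarily
conjugacy separable} (Theorem \ref{coxeter}). A related statement, on virtual
retractions onto a subgroup of finite index, appears in \cite{G24}; we do not
use it.

The proof reduces to a finite group $F$ acting on a compact special group $H$.
The group $\wh H\rtimes F$ acts on a product of profinite trees, and on a
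subspace of it modelled on Guirardel's core \cite{Gu}. We show that the fixed
set of $F$ in this subspace is connected. For groups of prime order this is
Smith theory, the counterpart of the cohomological argument of \cite{MZ}. We can
pass from one prime to another because a connected subset of a profinite tree
is acyclic for all primes. Most of the work goes into showing that the subspace
is covered, modulo $\wh H$, by the closures of finitely many flats. This rests on
the fact that automorphisms of $H$ distort its cubical geometry only along
finitely many classes of abelian subgroups, a point of view that we take from
Fioravanti \cite{F21,F25}. The basic theory of CAT(0) cube complexes (walls,
medians, gates) is used freely.

\medskip
We write $g^h=h^{-1}gh$. A hat denotes profinite completion and a bar denotes
closure. ``Has a power in $K$'' always refers to a non-zero exponent. A set, or a
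complex, is {\it $K$-finite} if it consists of finitely many $K$-orbits of points,
or of cells.

\section{Preliminary results}

\subsection{Centralizers and convex subgroups}

Let $A$ be a right-angled Artin group with finite standard generating set $V$.
For $\Lambda\subseteq V$ put $A_\Lambda=\langle\Lambda\rangle$, and let
$\lk\Lambda$ be the set of generators outside $\Lambda$ that commute with all of
$\Lambda$. We identify $A$, with its word metric, with the vertex set of the
universal cover $S$ of the Salvetti complex. We write $[x,y]$ for the union of
the geodesics from $x$ to $y$, and $N_R$ for $R$-neighbourhoods. Convex subsets
are identified with the subcomplexes they span. The wall $\omega$ dual to an edge
$(y,yv)$ has {\it label} $v$ and stabilizer $yA_{\lk v}y^{-1}$. The element
$\sigma_\omega=yvy^{-1}$ depends only on $\omega$, and it stabilizes every wall
that crosses $\omega$. Walls with the same label do not cross.

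A subgroup $K\le A$ is {\it convex} if there is a non-empty $K$-finite convex
subset of $A$, called a {\it core} of $K$. A group is virtually compact special if
and only if it has a subgroup of finite index isomorphic to a convex subgroup of
some $A$ \cite{HW08}. We use two standard facts.
\begin{itemize}
\item[(F1)] If $[x,y]\subseteq N_R(\Sigma)$ for all $x,y\in\Sigma$, then the convex
hull of $N_R(\Sigma)$ lies in $N_{R'}(\Sigma)$, where $R'$ depends only on $R$ and
$A$ (see \cite{H08}).
\item[(F2)] The intersection of a $K_1$-finite and a $K_2$-finite subset of $A$ is
$(K_1\cap K_2)$-finite.
\end{itemize}
Thus convexity of subgroups is preserved by commensurability in $A$ and by
finite intersections, and a core can be chosen to contain any given finite set.

An {\it atom} is an element $u=xu_0x^{-1}\neq1$ that is not a proper power, where
$u_0$ is cyclically reduced and its support $\Lambda$ is not the union of two
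disjoint non-empty commuting sets. The line through $x$ that reads the powers of
$u_0$ is an {\it axis} of $u$. By Servatius' theorem \cite{Se},
$$C_A(u)=\langle u\rangle\times u^\perp,\qquad u^\perp=xA_{\lk\Lambda}x^{-1}.$$
Let $\chi_u:C_A(u)\to\zz$ be the projection to the first factor. All axes of $u$
cross the same walls, and $u^\perp$ stabilizes each of these walls. Every $g\in A$
is uniquely a product of non-zero powers of distinct commuting atoms (taken up
to inversion), its {\it components}, and $C_A(g)$ is the intersection of their
centralizers. An atom $u$ is a component of $g$ exactly when $g\in C_A(u)$ and
$\chi_u(g)\ne0$. Centralizers of elements are convex. If $B\le A$ is abelian, the
components of its elements form a basis of a convex free abelian group
$B^+\ge B$.

\begin{lem}\label{axes}
There is a constant $c$ such that the following hold for every atom $z$ and every
wall $\omega$ crossing an axis $\ell$ of $z$.
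\begin{itemize}
\item[(i)] Only finitely many walls of $\ell$ cross $\omega$. An element that
stabilizes $\omega$ and $z^c\omega$ commutes with $z$.
\item[(ii)] If a core $Y$ of $K$ has $m$ orbits of vertices and is crossed by
$\omega$ and $z^{c+m}\omega$, then $z$ has a power in $K$.
\item[(iii)] Every component of an element of a convex subgroup $K$ has a power in
$K$.
\end{itemize}
\end{lem}

\begin{proof}
Walls with equal or non-commuting labels are disjoint, and disjointness is
transitive along a geodesic. Since $z$ is an atom, walls of $\ell$ that are more
than $|V|+1$ periods apart are therefore disjoint. So for $c=2|V|+5$ there is a
period of $\ell$, from $p$ to $zp$, all of whose walls separate $\omega$ from
$z^c\omega$.

(i) The separating walls with a given label form a finite chain, so the element
stabilizes each of them. Hence it commutes with the elements $\sigma$ of the walls
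of the period, and $z$ is a product of these and their inverses.

(ii) All walls between $p$ and $z^mp$ cross $Y$. If $y$ is the gate of $p$ in $Y$,
then the gate of $z^ip$ is $z^iy$ for $0\le i\le m$. Two of these points lie in the
same $K$-orbit.

(iii) If $z$ is a component of $g\in K$, then $g$ shifts the chain
$(z^i\omega)_{i\in\zz}$. So these walls cross every $g$-invariant convex set, and
(ii) applies.
\end{proof}

\begin{lem}\label{local}
Let $\Delta$ be a connected graph immersed in the Cayley graph of $A$. Suppose that
whenever the images of two edges at a vertex span a square, the boundary of the
square lifts to a cycle through them. Then the immersion is injective and has
convex image.
\end{lem}

\begin{proof}
A word can be transformed into any reduced word for the same element by swapping
commuting letters and cancelling. Both moves lift to paths in $\Delta$ and keep
their endpoints.
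\end{proof}

\begin{lem}\label{combination}
Let $K\le A$ be convex. Let $\mathcal L$ be a finite union of $K$-conjugacy classes
of atoms, no two of them inverse to each other and none having a power in $K$. Let
$J$ be the right-angled Artin group on generators $t_z$, $z\in\mathcal L$, in which
$t_z$ and $t_{z'}$ commute when $z$ and $z'$ do. For all large $n$, the homomorphism
$\theta:J\rtimes K\to A$ that is the identity on $K$ and sends $t_z$ to $z^n$ is
injective and has convex image.
\end{lem}

\begin{proof}
Choose an axis for one atom in each class, and take all $K$-translates of these
axes. Let $C$ be a core of $K$ meeting all of them, and let $Y$ be the hull of the
union of $C$ and these axes. By Lemma \ref{axes}(iii) we have $C_K(z)\le z^\perp$, so
we can choose walls $\omega_z$ crossing the axes of $z$ in a $K$-equivariant way.
Apply Lemma \ref{axes}(ii) to $C$ and to the hulls of the axes. It gives $i_0$ such
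that, for every $z$, the set $C$ and the chosen axes of all $z'\neq z$ lie between
$z^{-i_0}\omega_z$ and $z^{i_0}\omega_z$. For $n\ge2(i_0+c)$ put
$$\omega_z^-=z^{-\lfloor n/2\rfloor}\omega_z,\qquad\omega_z^+=z^n\omega_z^-.$$
Let $Y_0$ be the convex set of points of $Y$ that lie between $\omega_z^-$ and
$\omega_z^+$ for all $z$. It is contained in the hull of $C$ and finitely many
$K$-orbits of finite segments of axes, so it is $K$-finite.

(a) {\it If a wall $\omega$ crosses $Y$ and $\omega_z^\pm$ but not the axes of $z$,
then $z\omega=\omega$.} Indeed, $\omega$ crosses $C$ or a chosen axis of some
$z'\ne z$, so it also crosses $z^{\mp c}\omega_z^\pm$. By Lemma \ref{axes}(i) the
atoms $\sigma_\omega$ and $z$ commute. They are distinct, so
$z\in\sigma_\omega^\perp$, which is the stabilizer of $\omega$.

(b) {\it If $\omega_z^\pm$ crosses $\omega_{z'}^+$ or $\omega_{z'}^-$, then $z$ and
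$z'$ commute.} Say it crosses $\omega_{z'}^+$. Since it crosses a chosen axis of $z$,
it also crosses $z'^{-c}\omega_{z'}^+$. By (a) both of these walls are
$z$-invariant, and Lemma \ref{axes}(i) applies.

(c) {\it If $y\in Y_0$ is adjacent to $y'$ across $\omega_z^\pm$, then
$z^{\mp n}y'\in Y_0$.} This is clear for the edge $(p,p')$ dual to $\omega_z^\pm$ on
a chosen axis of $z$. A wall $\omega$ separating $p'$ from $y'$ crosses $Y_0$ and
$\omega_z^\pm$. By (a), the wall $z^{\mp n}\omega$ either equals $\omega$ or crosses
both the axes of $z$ and $\omega_z^\mp$. In each case it crosses $Y$ and is none of
the walls $\omega_{z'}^+,\omega_{z'}^-$. Hence $z^{\mp n}y'$ lies in $Y_0$ together
with $z^{\mp n}p'$.

Let $\Delta$ be the graph obtained from $J\times Y_0$ by joining $(j,y)$ to
$(jt_z^{\pm1},z^{\mp n}y')$ in the situation of (c). It is connected. The map
$(j,y)\mapsto\theta(j)y$ matches the edges at $(j,y)$ with the $\theta(j)$-translates
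of the edges of $Y$ at $y$. Squares lift: this is clear unless both edges leave
$Y_0$, and then it follows from (b), since each of two commuting atoms stabilizes
the walls of the other. By Lemma \ref{local}, $\Delta$ embeds as a convex set. The
group $J\rtimes K$ acts on $\Delta$ freely with finitely many orbits, and the
embedding is $\theta$-equivariant.
\end{proof}

\subsection{Changing the embedding}

In this subsection $H\le A$ is convex with a core $X\ni1$, and $H$ is also embedded
as a convex subgroup of a second right-angled Artin group $A'$, with a core
$X'\ni1$. The words convex$'$, atom$'$ and component$'$ refer to $A'$. Call $L\le H$
{\it saturated} if every component (in $A$) of an element of $L$ has a power in $L$.

A {\it rectangle} is a quadruple $x,xa,xb,xab$ with $a\in A_\Lambda$ and
$b\in A_{\lk\Lambda}$. We recall two ways in which rectangles arise.
\begin{itemize}
\item[(R1)] For any $x,y,w$, each $m\in[x,y]$ is a corner of a rectangle whose
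adjacent corners lie in $[x,w]$ and $[w,y]$ and whose opposite corner is the median
of $x,y,w$.
\item[(R2)] Let $Y_1,Y_2$ be convex. The gates in $Y_1$ of two points of $Y_2$,
together with their own gates in $Y_2$, form a rectangle.
\end{itemize}
In the next proof we cone off the large rectangles, as in \cite{G21}.

\begin{pro}\label{criterion}
A saturated convex$'$ subgroup $L\le H$ is convex.
\end{pro}

\begin{proof}
We use induction on $|V|$.

\medskip\noindent
{\bf Case 1}: the centre $Z$ of $H$ is non-trivial. After conjugation,
$Z^+\le A_\Lambda$ and $H\le Z^+\times A_{\lk\Lambda}$ for some $\Lambda\neq\emptyset$.
The projection $p:H\to A_{\lk\Lambda}$ has kernel $Z$. It preserves convexity of
subgroups, because convex subsets of $A_\Lambda\times A_{\lk\Lambda}$ are products.
The same applies in $A'$. So $H/Z$ has two convex embeddings, and $p(L)$ is saturated
and convex$'$. By induction it is convex. Let $B\le Z^+$ be generated by those atoms
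of $Z^+$ that are components of elements of $L$. Since $L$ is saturated, it has
finite index in the convex group $B\times p(L)$.

\medskip\noindent
{\bf Case 2}: $H$ is arbitrary. For each $f$ in a finite set
$\Phi\subseteq H\setminus\{1\}$ choose cores of $C_H(f)$ in $X$ and in $X'$, and call
their $H$-translates {\it regions}. We can choose $\Phi$ and $r$ so that, in both $X$
and $X'$,
\begin{itemize}
\item[$(*)$] if a side of a rectangle is longer than $r$, then the ends of an adjacent
side are within distance $r$ of a common region.
\end{itemize}
Indeed, the pairs $(x,\Lambda)$ with $x\in X$ form finitely many $H$-orbits, and
$X\cap xA_\Lambda$ is finite modulo $H_{x,\Lambda}=H\cap xA_\Lambda x^{-1}$. If this
set has large diameter, then $H_{x,\Lambda}$ contains some $f\ne1$, and
$H_{x,\lk\Lambda}\le C_H(f)$. Put one such $f$ in $\Phi$ for each orbit, and do the
same for $X'$.

Let $d^*$ be the metric on $X$, or $X'$, obtained by joining any two vertices of a
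region by an edge. Both spaces contain $H$ as a coarsely dense subset, and their
regions correspond up to bounded distance. So the identity of $H$ is a
quasi-isometry between them for $d^*$ as well as for the original metrics. By (R1)
and $(*)$, $[x,y]$ lies in a uniform $d^*$-neighbourhood of $[x,w]\cup[w,y]$, and it
has $d^*$-diameter at most $1$ if $d^*(x,y)\le1$. By
\cite[Proposition 3.1]{Bo}, these two properties imply that $(X,d^*)$ is hyperbolic
and that $[x,y]$ is uniformly Hausdorff close to a $d^*$-geodesic from $x$ to $y$.

Call a pair $x,y\in L$ {\it $R$-good} if $[x,y]\subseteq N_R(L)$ in $X$. By (F1) it
suffices to show that all pairs are uniformly good.

(a) {\it For each $R$ there is $R'$ such that, if $x,w$ and $w,y$ are $R$-good, then
$x,y$ is $R'$-good.} By (R1) we only have to consider a rectangle with
$q,qa,qb\in N_R(L)$, and bound the distance from $qab$ to $L$. There are finitely many
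$L$-orbits of pairs $(q,\Lambda)$. So (F2) gives $qa=lqa_0$, with
$l\in L\cap qA_\Lambda q^{-1}$ and $a_0\in A_\Lambda$ of bounded length. Then
$qab=l(qb)a_0$ is close to $L$.

(b) {\it Any $x,y\in L$ are joined by a uniform $d^*$-quasi-geodesic
$x=x_0,\dots,x_k=y$ in $L$ whose consecutive pairs are uniformly good.} Call two points
of $L$ linked if they are within $R_0$ of each other or of a common region. Project a
$d^*$-geodesic of $X'$ to a core of $L$ in $X'$ by the gate map. By (R2) and $(*)$, two
points of a region go to points within $r$ of a common region. So, for a suitable
$R_0$, the points $x,y$ are joined by a chain of links whose length is linearly bounded
in $d^*(x,y)$. A shortest chain is then a uniform quasi-geodesic.

Up to the action of $L$, only finitely many regions meet $N_{R_0}(L)$. The points of $L$
within $R_0$ of such a region form finitely many orbits of a group $L\cap C_H(f)$ with
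$f\ne1$. This group is saturated and convex$'$, so it is convex by Case 1 applied to
$C_H(f)$. Hence linked pairs are uniformly good, and (b) follows.

Now let $m\in[x,y]$. By hyperbolicity $m$ is $d^*$-close to some $x_l$. Put
$i=\max(0,l-N)$ and $j=\min(k,l+N)$ for a large constant $N$, and let $m'$ be the median
of $m,x_i,x_j$. By (a), $m'$ is uniformly close to $L$. A wall separating $m$ from $m'$
separates $m$ from $x_i$ and $x_j$, and has $x$ or $y$ on the side of $m$. If it has $x$
on that side, then $i=l-N$ and the wall crosses $[x,x_i]$. For large $N$ the convex sets
$[x,x_i]$ and $[m,x_j]$ are $d^*$-far apart. Apply (R2) and $(*)$ to these sets and the
points $m,m'\in[m,x_j]$: there are at most $r$ such walls. The same holds for $y$. So
$d(m,m')\le2r$.
\end{proof}

\begin{pro}\label{envelope}
Let $K\le H$ be convex$'$ and let $\mathcal B$ be a finite family of abelian subgroups of
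$H$. There is a convex subgroup $J\rtimes K\le H$ such that:
\begin{itemize}
\item[(i)] $J$ is a right-angled Artin group whose standard generators form finitely many
$K$-conjugacy classes, and distinct generators in the same class do not commute;
\item[(ii)] each $B\in\mathcal B$ has a subgroup of finite index contained in
$K\langle Q\rangle$, for some set $Q$ of commuting standard generators.
\end{itemize}
\end{pro}

\begin{proof}
Call an atom of $A$ {\it salient} if it is a component of a central element of one of the
groups $H\cap xA_\Lambda x^{-1}$, $x\in X$. Salient atoms form finitely many $H$-conjugacy
classes and have powers in $H$. For $L\le H$ let $\Sal(L)$ be the set of salient
components of elements of $L$.

\medskip\noindent
{\bf Step 1}: {\it a convex$'$ subgroup $L$ is saturated if every $u\in\Sal(L)$ has a power
in $L$.} By Lemma \ref{axes}(iii), each element of $L$ has a power that is a product of
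commuting elements of $L$, each a power of an atom$'$. So it suffices to show that a
power $g\in H$ of an atom$'$ $z$ has at most one non-salient component. Passing to a
power, write $g=g_1\cdots g_k$, where $g_i\in H$ is a power of the component $u_i$. All
$g_i$ commute with $z$, and we may assume $\chi_z(g_1)\ne0$. Then $z$ is a component$'$ of
$g_1$, so
$$C_H(g_1)\le C_H(g)\le C_H(g_i).$$
Thus $g_i$ is central in $H\cap u_1^\perp$ for $i>1$. Since $u_1$ has an axis in $X$, the
atom $u_i$ is salient.

\medskip\noindent
{\bf Step 2}: {\it if $L$ is convex$'$, then $\Sal(L)$ is a finite union of $L$-conjugacy
classes.} Take a core $Y\subseteq X'$ of $L$ and, $H$-equivariantly, cores
$Y_u\subseteq X'$ of the groups $C_H(u)$ for salient $u$. Each vertex lies in finitely many
$Y_u$. So it suffices to bound $d(Y_u,Y)$ when $u$ is a component of some $g\in L$. The
element $g$ preserves $Y_u$ and $Y$, hence each wall separating them, so it commutes with
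the elements $\sigma$ of these walls. Suppose a shortest path from $Y_u$ to $Y$ contained
distinct vertices $y$ and $hy$ with $h\in H$. Then $h\in C_H(g)\le C_H(u)$ would preserve
$Y_u$, although $y$ and $hy$ are at different distances from $Y_u$. So $d(Y_u,Y)$ is less
than the number of $H$-orbits of vertices of $X'$.

\medskip\noindent
{\bf Step 3}: {\it the construction.} By Step 2 there is a finite union
$\mathcal U\subseteq H$ of $K$-conjugacy classes that contains a power of each
$u\in\Sal(K)$ and generators of each $B\in\mathcal B$. Consider the components$'$ of the
elements of the centres $Z(C_H(h))$, $h\in\mathcal U$. Let $\mathcal L$ consist of those
that have no power in $K$, one from each inverse pair. The choice can be made
$K$-invariant, as no atom is conjugate to its inverse. Apply Lemma \ref{combination} in $A'$,
with $n$ large and such that all $t_z=z^n$ lie in $H$. For $m\ge1$ put
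$J_m=\langle t_z^m:z\in\mathcal L\rangle$. Then $L_m=J_m\rtimes K$ is convex$'$ and
satisfies (i) and (ii); for (i), recall that distinct commuting atoms have disjoint cyclic
supports. Moreover, every element of $Z(C_H(h))$, $h\in\mathcal U$, has a power in $L_m$. By
Step 1 and Proposition \ref{criterion}, it remains to find $m$ such that every
$u\in\Sal(L_m)$ has a power in $L_m$.

The group $L_1$ acts on the Cayley graph of $J_1$, whose vertex set is $L_1/K$. It preserves
orientations of edges, and by (i) no wall crosses one of its translates. For
$u\in\Sal(L_1)$ the group $P_u=C_{L_1}(u)$ is convex$'$, hence finitely generated. So it
preserves a connected $P_u$-finite subgraph $\Delta_u$. By Step 2 we can choose these
subgraphs, and one integer $m$, so that each has fewer than $m$ orbits of edges.

Let $j\in J_1$, $\tau=jt_zj^{-1}$, and let $\omega$ be the wall dual to $(j,jt_z)$. We claim
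that if $m$ consecutive walls $\tau^i\omega$ cross $\Delta_u$, then $\tau\in P_u$. Indeed,
some $p\in P_u$ takes one of these walls to another. The stabilizer of $\omega$ is the
conjugate by $j$ of the group generated by $C_K(z)$ and the other generators commuting with
$t_z$, so it lies in $(jzj^{-1})^\perp$. Hence $jzj^{-1}$ is a component$'$ of $p$. Since
$p$ commutes with the powers of $u$ that lie in $H$, so does $\tau$.

Now let $u$ be a salient component of $g\in L_m$. By \cite{H23}, $g$ either fixes a vertex of
the Cayley graph of $J_m$ or translates along a geodesic line in it. Let
$j_0,\dots,j_k=g\cdot j_0$ be this vertex ($k=0$) or a period of this line. Then
$j_i=\tau_i^{\pm m}j_{i-1}$, where $\tau_i$ is a $J_m$-conjugate of some $t_z$. The subdivided
line is a geodesic in the Cayley graph of $J_1$. The $g$-translates of any of its walls form
a chain shifted by $g$, so its walls cross the $g$-invariant connected graph $\Delta_u$. By
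the claim all $\tau_i$ lie in $P_u$. Thus
$$g=\tau_k^{\pm m}\cdots\tau_1^{\pm m}g_0,\qquad g_0\in P_u\cap j_0Kj_0^{-1},$$
and $\chi_u$ is non-zero on one of the factors. After conjugating in $L_m$, the atom $u$ is a
component of an element of $K$ or of some $t_z$. In the first case a power of $u$ lies in
$\mathcal U$. In the second, $z$ is a component$'$ of an element of $Z(C_H(h))$ with
$h\in\mathcal U$, so $C_H(h)\le C_H(t_z)\le C_H(u)$. In both cases $u$ has a power in some
$Z(C_H(h))$, $h\in\mathcal U$, and hence in $L_m$.
\end{proof}

\subsection{The profinite topology}

A convex subgroup $K\le A$ is a virtual retract \cite{HW08}. So $\ol K\cap A=K$ and
$\ol K=\wh K$. The same then holds for an abelian subgroup $B$, since $B\le B^+$. We need two
further results. Minasyan \cite[Corollaries 2.1 and 12.3]{Mi} proved that a convex subgroup
$K$ is conjugacy separable and that $C_{\wh K}(k)=\ol{C_K(k)}$ for all $k\in K$. Reyes
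\cite{R} and Shepherd \cite{Sh} proved that products of two and of three convex subgroups,
respectively, are closed in $A$.

\begin{lem}\label{cosets}
\begin{itemize}
\item[(i)] Let $K_1,K_2,K_3$ be convex and $g_1,g_2,g_3\in A$. The solutions of
$k_1g_1k_2g_2k_3g_3=1$ in $\prod K_i$ are dense in the set of solutions in $\prod\ol{K_i}$.
\item[(ii)] If $K_1,K_2$ are both convex or both abelian and $g\in A$, then
$\ol{K_1}\cap\ol{K_2}g=\ol{K_1\cap K_2g}$.
\end{itemize}
\end{lem}

\begin{proof}
Given a solution $(\kappa_i)$ and an open normal subgroup $U$ of $\wh A$, pick
$k_i\in K_i\cap\kappa_iU$. The set $\prod k_i(K_i\cap U)g_i$ is a translate of a product of
three convex subgroups. Its closure contains $1$, so it contains $1$. This proves (i), and the
convex case of (ii) follows. In the abelian case apply this to $K_1^+$ and $K_2^+$. Then
intersect with $\ol{K_1}$ and with $\ol{K_2}g$ in turn, using that closure commutes with
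intersection of cosets in a finitely generated abelian group.
\end{proof}

For $v\in V$ let $T_v$ be the tree dual to the walls with label $v$. Its vertices and edges are
the cosets of $A_{V\setminus v}$ and of $A_{\lk v}$. Let $\pi_v:S\to T_v$ be the natural map. We
form the compact spaces
$$\wh S=\varprojlim U\backslash S,\qquad\wh T_v=\varprojlim U\backslash T_v,$$
where $U$ ranges over the normal subgroups of finite index in $A$. They contain $S$ and $T_v$,
the vertex set of $\wh S$ is $\wh A$, and $\pi_v$ extends to an $\wh A$-equivariant map
$\wh S\to\wh T_v$.

\begin{lem}\label{coordinates}
The map $(\pi_v):\wh S\to\prod\wh T_v$ is injective. A tuple lies in its image as soon as every
pair of its coordinates comes from a point of $\wh S$.
\end{lem}

\begin{proof}
The standard retractions $\rho_\Lambda:\wh A\to\ol{A_\Lambda}$ commute, so
$\ol{A_\Lambda}\cap\ol{A_{\Lambda'}}=\ol{A_{\Lambda\cap\Lambda'}}$. If a coset of a third such
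subgroup meets $\ol{A_\Lambda}$ in $a$ and also meets $\ol{A_{\Lambda'}}$, then
$\rho_{\Lambda'}(a)$ lies in all three sets. By induction, finitely many pairwise intersecting
cosets of such subgroups have a common point.

A point of $\wh S$ is a pair $(g,\tau)$, where $g\in\wh A$ and $\tau\in[0,1)^V$ is supported on
commuting generators. Its image in $\wh T_v$ is $(g\ol{A_{\Lambda_v}},\tau_v)$, where
$\Lambda_v=\lk v$ if $\tau_v>0$ and $\Lambda_v=V\setminus v$ otherwise. Since
$\bigcap\Lambda_v=\emptyset$, both statements follow.
\end{proof}

Define the {\it profinite hull} of $\Sigma\subseteq A$ by
$$\PH(\Sigma)=\{g\in\wh A:\ \pi_v(g)\in\pi_v(\ol\Sigma)\text{ for all }v\in V\}.$$

\begin{lem}\label{retraction}
Let $Y$ be a core of $K$.
\begin{itemize}
\item[(i)] $\PH(Y)=\ol Y$.
\item[(ii)] If $t,t'$ are points of the subtree $\pi_v(Y)$, then every $\kappa\in\ol K$ with
$\kappa t=t'$ lies in the closure of $\{k\in K:kt=t'\}$.
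\end{itemize}
\end{lem}

\begin{proof}
We use the canonical retraction of \cite{HW08}, in the manner of \cite{Sh}. We may assume
$1\in Y$. For $y\in Y$ put $y*v=yv$ if $yv\in Y$; otherwise let $y*v$ be the other end of the
finite segment $Y\cap y\langle v\rangle$. If $v,w$ commute, then $Y\cap y\langle v,w\rangle$ is a
product. So this defines a right action of $A$ on $Y$, which commutes with $K$. Put $r(g)=1*g$.
On the stabilizer $A_0$ of $K\in K\backslash Y$ the map $r$ is a homomorphism to $K$, and
$r(ag)=r(a)r(g)$ for $a\in A_0$. As $A_0$ has finite index, $r$ extends continuously to
$\wh A\to\ol Y$. It is the identity on $\ol Y$, and $r(yA_\Lambda)\subseteq Y\cap yA_\Lambda$ for
$y\in Y$.

If $g\in\PH(Y)$, then $r(g)\in g\ol{A_{V\setminus v}}$ for every $v$, so $g=r(g)\in\ol Y$. In (ii),
let $t,t'$ lie in the cells $yA_\Lambda$, $y'A_\Lambda$, with $y,y'\in Y$. Then
$\kappa y=r(\kappa y)\in\ol{Y\cap y'A_\Lambda}$. By (F2), $\kappa y=\kappa'y''$ with $y''\in Y$ and
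$\kappa'$ in the closure of the stabilizer $K_{t'}$. So $\kappa'^{-1}\kappa\in\ol K\cap A=K$, and
(ii) follows.
\end{proof}

Let $H\le A$ again have a second convex embedding. Call a subset of $A$ {\it flat} if it is a
finite union of cosets $Bg$, with $B\le H$ abelian and $g\in A$.

\begin{pro}\label{hull}
If $K\le H$ is convex$'$ and $D$ is flat, then $\PH(KD)\subseteq\ol K\,\ol{D'}$ for some flat set
$D'$.
\end{pro}

\begin{proof}
Take $L=J\rtimes K$ from Proposition \ref{envelope}, for the abelian groups that occur in $D$. Let
$Y$ be a core of $L$ containing $1$ and $KD$. Let $t_1,\dots,t_s$ represent the classes of standard
generators of $J$, and let $L_i$ be generated by $K$ and the generators outside the class of $t_i$.
By \ref{envelope}(i),
$$L=L_i*_{E_i}(E_i\times\langle t_i\rangle),$$
where $E_i$ is generated by $C_K(t_i)$ and the other generators commuting with $t_i$. The second
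factor is $C_L(t_i)$, so it is convex. For $n\ge2$ put $L_{i,n}=\langle L_i,t_i^n\rangle$ and
$\Sigma_{i,n}=L_{i,n}\langle t_i\rangle$.

We claim that there is $R$, independent of $n$, with $[x,y]\subseteq N_R(\Sigma_{i,n})$ for all
$x,y\in\Sigma_{i,n}$. Let $T$ be the Bass--Serre tree of the amalgam. Let $(o,q_0)$ be its base
edge, with $o$ fixed by $L_i$. Choose an equivariant map $p:Y\to Lo$ with $p(1)=o$. For
$q\in Lq_0$, the edges of $Y$ whose ends have images separated by $q$ form finitely many orbits
under the stabilizer of $q$. Choose, equivariantly, cores $Y_q$ of these stabilizers that contain
these edges, with $1\in Y_{q_0}$. The $L_{i,n}$-translates of the base edge form a subtree $T_n$,
which contains all edges at each of its vertices in $Lo$.

Let $m\in[x,y]$. If $p(m)\in T_n$, then $m$ is uniformly close to $L_{i,n}$. Otherwise the vertex of
$T_n$ nearest to $p(m)$ is $q=lq_0$ for some $l\in L_{i,n}$. Either $q$ separates $p(x)$ from $p(m)$,
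or $x\in lC_L(t_i)\subseteq Y_q$. In both cases a geodesic from $x$ to $m$ meets $Y_q$. The same
holds for $y$, so $m\in Y_q$ by convexity. Finally $Y_q$ is uniformly close to
$lC_L(t_i)\subseteq\Sigma_{i,n}$. This proves the claim.

By \ref{envelope}(ii) we can enlarge $R$ so that $KD\subseteq N_R(\Sigma_{i,n})$ for all $i$ and $n$.
Let $Y_n$ be the intersection of $Y$ and the convex hulls of the sets $N_R(\Sigma_{i,n})$,
$1\le i\le s$. By (F1) and (F2) it is a core of $L\cap\bigcap_iL_{i,n}$, and it lies within a
distance independent of $n$ from each $\Sigma_{i,n}$. Lemma \ref{retraction} gives
$\PH(KD)\subseteq\ol{Y_n}$.

Write a point of $Y_n$ as $kjy_0$, with $k\in K$, $j\in J$ and $y_0$ in a fixed finite set. Since $j$
is uniformly close to $\Sigma_{i,n}$, for each $i$ we have
$$j=j_is_i^{a_i}e_i,\qquad j_i\in J\cap L_{i,n},$$
where $s_i$ is a generator in the class of $t_i$, and both $s_i$ and $e_i\in J$ belong to a finite
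set independent of $n$. Let $b$ bound the lengths of the elements of this set. Let $J(n)$ be the
normal closure in $J$ of the $n$-th powers of the generators. We look at reduced words in $J/J(n)$,
a graph product of cyclic groups. Say that a syllable follows another if it does so in every reduced
word for the given element. Call a syllable long if its exponent is not congruent modulo $n$ to an
integer in $[-b,b]$.

The image of $j_is_i^{a_i}$ has at most one syllable in the class of $t_i$, a power of $s_i$, and no
syllable follows it. Multiplication by a letter of $e_i$ creates, changes or deletes one final
syllable, and the syllables created in this way are not long. So the image of $j$ has at most $b+1$
syllables in the class of $t_i$, with letters from a fixed finite set. Only the original power of
$s_i$ can be long among them, and no long syllable follows it. As this holds for all $i$, the long
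syllables commute and can be made consecutive. Thus $j\in J(n)\,e\langle Q\rangle e'$, where $e$, $e'$
and the set $Q$ of commuting generators have finitely many possibilities, independent of $n$.

The union $D'$ of the sets $e\langle Q\rangle e'y_0$ is flat, and $Y_n\subseteq KJ(n)D'$. Every open
normal subgroup of $\wh A$ contains some $J(n)$. Hence $\bigcap_n\ol{Y_n}\subseteq\ol K\,\ol{D'}$.
\end{proof}

\subsection{Products of trees}

For $R\subseteq T\times T'$ and $M\subseteq T$, let $R(M)$ be the set of $t'$ such that $(t,t')\in R$
for some $t\in M$. We say that $R$ has {\it connected fibres} if the fibres of both of its projections
are connected. The next lemma is essentially due to Guirardel \cite{Gu}.

\begin{lem}\label{guirardel}
Let $H$ act on trees $T,T'$ without inversions and with finitely generated vertex and edge stabilizers.
Every $H$-finite subcomplex of $T\times T'$ that projects onto both factors lies in an $H$-finite
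subcomplex with connected fibres.
\end{lem}

\begin{proof}
Replace each fibre over $T$ by the subtree it spans, obtaining $R$. Then do the same to the fibres of
$R$ over $T'$, obtaining $R'$. Both are $H$-finite subcomplexes, because stabilizers are finitely
generated. If $s\in R'(t)$, then $t\in[t_1,t_2]$ for some $t_1,t_2$ with $s\in R(t_1)\cap R(t_2)$. Fix
$s_0\in R(t)$. The sets $R([t,t_1])$ and $R([t,t_2])$ are connected, so both contain $[s,s_0]$. Hence
$[s,s_0]\subseteq R'(t)$, and $R'(t)$ is connected.
\end{proof}

Call a compact space {\it acyclic} if it has the \v Cech cohomology of a point with coefficients
$\ff_p$, for every prime $p$. We use two classical theorems. By Vietoris--Begle, a compact space that
maps onto an acyclic space with acyclic fibres is acyclic. By Smith theory
\cite[Chapter III, \S7]{Br}, the fixed set of a group of prime order acting on a compact acyclic space
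is connected.

The space $\wh T_v$ has dimension at most $1$. It is acyclic, since a class in
$H^1(U\backslash T_v,\ff_p)$ is determined by a homomorphism $U\to\ff_p$, and so dies in the limit. In
an acyclic space of dimension at most $1$, every closed subset has trivial $H^1$, by the exact sequence
of the pair. So its {\it subcontinua}, the non-empty closed connected subsets, are acyclic. By
Mayer--Vietoris, the intersection of two subcontinua is empty or a subcontinuum. Helly's property
follows: finitely many pairwise intersecting subcontinua have a common point. (For three of them,
$M_3\cap(M_1\cup M_2)$ is connected; then use induction.)

\begin{pro}\label{fixed}
Let $(T_a)_{a\in I}$ be a finite family of acyclic compact metrizable spaces of dimension at most $1$.
For $a\ne b$ let $R_{ab}\subseteq T_a\times T_b$ be closed with connected fibres, $R_{ba}$ being the
transpose of $R_{ab}$. Suppose that
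$$Z=\{(t_a):\ (t_a,t_b)\in R_{ab}\text{ for all }a\ne b\}$$
projects onto every $T_a$. Let a finite group $F$ act on $\bigsqcup T_a$, permuting the indices freely
and preserving the family $(R_{ab})$. Then the fixed set $Z^F$ is empty or connected.
\end{pro}

\begin{proof}
The fibres of $R_{ab}$ are subcontinua, so $R_{ab}(M)$ is a subcontinuum whenever $M$ is. By Helly's
property, the projection of $Z$ that forgets a coordinate $c$ is defined by the relations
$$t_b\in R_{ab}(t_a)\cap R_{cb}(R_{ac}(t_a)).$$
These are again closed with connected fibres. By induction, the projection $Z_{I'}$ of $Z$ to any set
$I'$ of coordinates is defined by such relations. We may therefore replace $R_{ab}$ by $Z_{\{a,b\}}$.
Then each $Z_{I'}$ is defined by the $R_{ab}$ with $a,b\in I'$.

We prove, by induction on $|F|$ and then on $|I|$, that $Z^F\cap\prod M_a$ is empty or acyclic for any
subcontinua $M_a\subseteq T_a$. Fix $c\in I$ and put
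$$U_F=\{t\in T_c:\ (t,ft)\in R_{c,fc}\text{ for all }1\ne f\in F\}\cong(Z_{Fc})^F.$$
This closed set is empty or connected. For $F=1$ this is clear. If $F$ is not cyclic, then $U_F$ is the
intersection of the sets $U_{\langle f\rangle}$, to which induction applies. If $F\ne1$ is cyclic, take a
subgroup $F_0$ of prime index. Then $(Z_{Fc})^{F_0}$ is empty or acyclic by induction, and Smith theory
applies to $F/F_0$.

Put $M=U_F\cap\bigcap_ff^{-1}M_{fc}$ and $I'=I\setminus Fc$. We are done if $M$ or $I'$ is empty.
Otherwise project $Z^F\cap\prod M_a$ to $(Z_{I'})^F\cap\prod_{I'}M_a$. By equivariance, the fibre over
$(t_a)$ is $M\cap\bigcap_{a\in I'}R_{ac}(t_a)$, which is empty or a subcontinuum. The sets $R_{ac}(t_a)$
have a common point, since $(t_a)\in Z_{I'}$. By Helly's property the fibre is non-empty exactly when
each of them meets $M$. So the image of the projection is
$$(Z_{I'})^F\cap\prod_{a\in I'}\big(M_a\cap R_{ca}(M)\big).$$
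It is empty or acyclic by induction, and Vietoris--Begle completes the proof.
\end{proof}

\section{Principal results}

In the next three statements $H\le A$ is convex, $F$ is a finite group acting on $H$ by arbitrary
automorphisms, $G=H\rtimes F$, and $\gamma\in\wh H$ satisfies $F^\gamma\le G$.

\begin{pro}\label{omega}
There are a closed set $\Omega\subseteq\wh H$ containing $1$ and $\gamma$, and a flat set $D\subseteq H$,
such that:
\begin{itemize}
\item[(i)] a locally constant function on $\Omega$ that is constant on each set $\Omega\cap hH$ is
constant;
\item[(ii)] $f^h\in\ol Df$ for all $h\in\Omega$ and $f\in F$.
\end{itemize}
\end{pro}

\begin{proof}
Let $X\ni1$ be a core of $H$, and let $X_0\ni1$ be a set of representatives for its orbits of vertices.
The induced space $G\times_HX$ is a disjoint union of copies $fX$, $f\in F$, and $G$ acts on their
product. In the same way $G$ permutes the trees $T_a=f\pi_v(X)$, for $a=(f,v)\in F\times V$, and $\wh G$
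permutes their closures $\ol{T_a}=f\ol{\pi_v(X)}$. The vertex $o=(f\cdot1)_f$ of $\prod fX$ is fixed by
$F$, and the vertex $o'=(f^\gamma\cdot1)_f$ is fixed by $F^\gamma$. Choose a $G$-finite subcomplex $E$ of
$\prod fX$ that contains $o$ and $o'$ and projects onto every factor.

For $a\ne b$ let $R_{ab}$ be the least subcomplex of $T_a\times T_b$ with connected fibres that contains
the image of $E$. This family is $G$-invariant. The stabilizers in $H$ of cells of $T_a$ are isomorphic to
convex subgroups, so $R_{ab}$ is $H$-finite by Lemma \ref{guirardel}. Thus its closure in
$\ol{T_a}\times\ol{T_b}$ is $\wh HR_{ab}$, and Lemma \ref{retraction}(ii) gives
\begin{equation}\label{fibre}
\ol{R_{ab}}(t)=\ol{R_{ab}(t)}\qquad\text{for }t\in T_a.
\end{equation}
Hence $\ol{R_{ab}}$ has connected fibres. The set $Z$ defined by these closed relations is
$\wh G$-invariant and contains the image of $E$. By Proposition \ref{fixed}, $Z^F$ is connected. It
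contains the images of $o$ and $\gamma o'$.

For $a=(1,v)$ and $b=(1,w)$, the complex $R_{ab}$ is just the image of $X$, which already has connected
fibres. So Lemma \ref{coordinates} identifies $Z^F$ with
$$\mathcal C=\{\xi\in\wh S:\ (f\pi_v(\xi))_{f,v}\in Z\}.$$
This is a compact connected union of closed cubes, and it contains $1$ and $\gamma$. By Lemma
\ref{retraction}(i), each of its vertices is uniquely of the form $hx$, with $h\in\wh H$ and $x\in X_0$. Let
$\Omega$ be the set of all $h$ that occur. If $hx$ and $h'x'$ are adjacent, then
$h^{-1}h'\in\wh H\cap A=H$. So a function as in (i) induces a locally constant function on $\mathcal C$,
and (i) follows.

Let $hx$ be a vertex of $\mathcal C$, let $f\ne1$, and write $f^h=fc$ with $c\in\wh H$. Translating by
$h^{-1}$ we get
$$\big(\pi_v(x),\,f\pi_w(cx)\big)\in\ol{R_{(1,v),(f,w)}}\qquad\text{for all }v,w\in V.$$
The fibre of $R_{(1,v),(f,w)}$ over $\pi_v(x)$ is finite modulo the convex group
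$K_v=H\cap xA_{V\setminus v}x^{-1}$. So by (\ref{fibre}) there is a finite set $D_0$ with
$cx\in\PH(K_v^fD_0)$. Here and below, the sets $D_i$ can be chosen independently of $h,x,v,f$, because
there are finitely many triples $x,v,f$.

The group $K_v^f$ is convex$'$ for the embedding $k\mapsto fkf^{-1}$ of $H$ in $A$. By Proposition
\ref{hull}, $c\in\ol{K_v^f}\,\ol{D_1}$ with $D_1$ flat. Since $c\in\wh H$, we may take $D_1\subseteq H$. Put
$e=fc^{-1}f^{-1}$. Then $e\in\ol{D_2}\,\ol{K_v}$ for a flat set $D_2$, so
$\pi_v(ex)\in\pi_v(\ol{D_2x})$ for every $v$. In other words $ex\in\PH(D_2x)$. Proposition \ref{hull}, now
with $K=1$, gives $e\in\ol{D_3}$ for a flat set $D_3\subseteq H$. As $f^h=e^{-1}f$, (ii) holds with
$D=D_3^{-1}\cup\{1\}$.
\end{proof}

\begin{lem}\label{abelian}
There are finitely many subgroups $N\le G$, with $N\cap H$ abelian, such that each $F^h$, $h\in\Omega$,
lies in the closure of one of them.
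\end{lem}

\begin{proof}
By \ref{omega}(ii), $\Omega$ is a finite union of non-empty sets $\Omega'$ on which
$$f^h=\beta_f(h)g_f,\qquad\beta_f(h)\in\ol{B_f},$$
for fixed abelian groups $B_f\le H$ and fixed $g_f\in Hf$. Suppose that a non-zero homomorphism
$\varphi:B_f\to\zz$, extended to the completions, maps $\beta_f(\Omega')$ into a finite subset of $\zz$.
Then we can split $\Omega'$ into finitely many pieces, adjust $g_f$ on each, and replace $B_f$ by
$\ker\varphi$. By induction on the sum of the ranks we may assume that
\begin{itemize}
\item[$(\dagger)$] there is no such $\varphi$.
\end{itemize}
We show that one subgroup $N$ then suffices for $\Omega'$.

Fix $f,f'\in F$. Put $B_{(1)}=B_f$, $B_{(2)}=g_fB_{f'}g_f^{-1}$, $B_{(3)}=B_{ff'}$, and let
$\beta_{(i)}\in\ol{B_{(i)}}$ be the corresponding functions of $h$. With $g=g_fg_{f'}g_{ff'}^{-1}\in H$ we
have
\begin{equation}\label{cocycle}
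\beta_{(1)}\beta_{(2)}g=\beta_{(3)}.
\end{equation}
By Lemma \ref{cosets} there are $b_i\in B_{(i)}^+$ with $b_1b_2g=b_3$. Put $M_1=B_{(1)}^+$,
$M_2=b_1B_{(2)}^+b_1^{-1}$ and $M_3=B_{(3)}^+$. The elements
$$\zeta_1=\beta_{(1)}b_1^{-1},\qquad\zeta_2=b_1\beta_{(2)}b_2^{-1}b_1^{-1},\qquad
\zeta_3=b_3\beta_{(3)}^{-1}$$
satisfy $\zeta_i\in\ol{M_i}$ and $\zeta_1\zeta_2\zeta_3=1$.

We claim that every atom of one of the $M_i$ lies in another one. By cyclic symmetry, suppose that an atom
$u$ lies in $M_1$ only. Choose $v$ such that $u$ has an axis $\ell$ in $T_v$, and a vertex $p\in\ell$. For
$i=2,3$ let $Q_i\ni p$ be the image in $T_v$ of a core of $M_i$. By Lemma \ref{axes}(ii), $Q_i\cap\ell$ is
finite. If $m_1m_2m_3=1$ with $m_i\in M_i$, then the subtrees $m_1Q_2$ and $Q_3$ meet in $m_3^{-1}p$. So the
segment $[p,m_1p]$ of $\ell$ is covered by $Q_3\cap\ell$ and $m_1(Q_2\cap\ell)$. This bounds $\chi_u(m_1)$.
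By Lemma \ref{cosets}(i), $\chi_u(\zeta_1)$ lies in a finite subset of $\zz$, contrary to $(\dagger)$.

By the claim, any two atoms of the $M_i$ lie in a common $M_i$. So the $M_i$ generate an abelian group $M$.
It contains $b_1$, hence all the $B_{(i)}$ and $g$. By (\ref{cocycle}) and $(\dagger)$, a homomorphism
$M\to\zz$ that vanishes on $B_{(1)}B_{(3)}$ vanishes on $B_{(2)}$. So every element of $B_{(2)}$ has a power
in $B_{(1)}B_{(3)}$.

Since $f,f'$ were arbitrary, the groups $B_f$ commute. Let $B$ be the abelian group of all elements of $H$
that have a power in their product. We have shown that $g_fBg_f^{-1}\le B$. By (\ref{cocycle}),
$g_fg_{f'}g_{ff'}^{-1}\in\ol B\cap H=B$. Hence $N=\bigcup_fBg_f$ is a subgroup with $N\cap H=B$, and
$F^h\le\ol N$ for all $h\in\Omega'$.
\end{proof}

\begin{pro}\label{finite}
We have $\gamma\in C_{\wh H}(F)H$.
\end{pro}

\begin{proof}
Call $N\le G$ admissible for $h\in\Omega$ if $B=N\cap H$ is abelian and $F^h\le\ol N$. Then $\ol N$ is an
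extension of $\wh B$ by $F$, with complement $F^h$. Since $\wh B/B$ is uniquely divisible,
$H^i(F,B)\to H^i(F,\wh B)$ is an isomorphism of finite groups for $i=1,2$. So $N$ splits over $B$, and the
$\wh B$-conjugates of $F^h$ that lie in $N$ form exactly one $B$-conjugacy class. Let $\lambda(h)$ be the
$H$-conjugacy class containing it. If $N$ and $N'$ are admissible, then so is $N\cap N'$, by Lemma
\ref{cosets}(ii). Hence $\lambda(h)$ does not depend on $N$, and $\lambda$ is constant on each
$\Omega\cap hH$.

The set of $h$ for which a given $N$ is admissible is closed. On it $\lambda$ factors through a continuous
map to the finite group $H^1(F,\wh B)$. By Lemma \ref{abelian} finitely many such sets cover $\Omega$. So
$\lambda$ is defined and locally constant on $\Omega$, and \ref{omega}(i) gives $\lambda(1)=\lambda(\gamma)$.
Taking $N=F$ and $N=F^\gamma$, we see that $F^\gamma=F^k$ for some $k\in H$. Then $\gamma k^{-1}$ normalizes
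$F$. As it lies in $\wh H$, it centralizes $F$.
\end{proof}

Say that a residually finite group $G$ has {\it property} (C) if, for all $x_1,\dots,x_n$ and
$y_1,\dots,y_n$ in $G$,
$$\{\gamma\in\wh G:\ x_i^\gamma=y_i\text{ for all }i\}=\ol{\{g\in G:\ x_i^g=y_i\text{ for all }i\}}.$$
In particular, tuples that are conjugate in $\wh G$ are conjugate in $G$. Property (C) passes to subgroups
of finite index, because their closures are open. So it implies hereditary conjugacy separability. It also
passes to retracts: apply the retraction to the approximating elements.

\begin{thm}\label{main}
Every virtually compact special group $G$ has property {\rm(C)}. In particular, $G$ is hereditarily
conjugacy separable.
\end{thm}

\begin{proof}
Suppose $x_i^\gamma=y_i$. Let $H$ be a normal subgroup of finite index in $G$ that is isomorphic to a convex
subgroup of some $A$. Such subgroups form a base of the profinite topology, so it suffices to find a
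conjugator in $G\cap\gamma\wh H$. We may multiply $\gamma$ on the right by an element of $G$ and conjugate the
$y_i$ accordingly. So assume $\gamma\in\wh H$.

Put $Q=\langle x_1,\dots,x_n\rangle$, so that $Q^\gamma\le G$. Let $h_1,\dots,h_l$ generate $Q\cap H$. The
groups $C_i=C_H(h_1,\dots,h_i)$ are convex. Suppose $\gamma\in\ol{C_{i-1}}$, where $C_0=H$. By Minasyan's
theorem $\gamma\in\ol{C_H(h_i)}g$ for some $g\in H$. Lemma \ref{cosets}(ii) then gives $\gamma\in\ol{C_i}g'$
for some $g'\in H$, and we replace $\gamma$ by $\gamma g'^{-1}$. After $l$ steps $\gamma\in\ol C=\wh C$, where
$C=C_H(Q\cap H)$.

The finite group $F=Q/(Q\cap H)$ acts on $C$ by conjugation. For $q\in Q$ we have
$\gamma^{-1}q\gamma q^{-1}\in\ol C\cap G=C$. This means that $F^\gamma\le C\rtimes F$ in $\wh C\rtimes F$. By
Proposition \ref{finite}, $\gamma=\gamma_0k$, where $k\in C$ and $\gamma_0$ centralizes $Q$. Hence $x_i^k=y_i$
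for all $i$.
\end{proof}

We turn to a finitely generated Coxeter group $W$. Let $Y$ be the vertex set of its Niblo--Reeves complex
\cite{NR}. This is a locally finite, finite dimensional CAT(0) cube complex that contains the Cayley graph of
$W$ isometrically. Its walls correspond to the reflections. Two walls cross exactly when their unit roots
satisfy $|(\alpha,\beta)|<1$ for the Tits form, and only finitely many such values occur (see \cite{C}). By
Haglund and Wise \cite{HW10}, some torsion free subgroup $W_0$ of finite index has special quotient. So $W_0$
embeds in some $A$, and $Y$ embeds equivariantly as a convex subset of $A$. In general $Y$ is not $W$-finite
\cite{CMu}. We repair this by adding translations, in the spirit of Wise's treatment of cusps \cite{W}.

Call $P\le W$ {\it affine} if it is a parabolic subgroup $gW_\Theta g^{-1}$ of irreducible affine type,
possibly infinite dihedral. There are finitely many conjugacy classes of these, so the constants below do not
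depend on $P$. The normalizer of $P$ is $P\times P^\perp$, where $P^\perp=gW_{\Theta^\perp}g^{-1}$ and
$\Theta^\perp$ consists of the other generators commuting with $\Theta$. The coset
$gW_{\Theta\cup\Theta^\perp}$ depends only on $P$ \cite[\S3.1]{K}. Let $Y_P$ be its convex hull. It is crossed
exactly by the walls of $P\times P^\perp$. The walls of $P$ fall into some number $N$ of parallel classes, and
$Y_P$ is the product of $\zz^N$ and a factor dual to the walls of $P^\perp$. Let $h_P:Y\to\zz^N$ record the
position relative to the walls of $P$, with origin at a point of $W$. The set $h_P(W)$ is at finite Hausdorff
distance from the rational subspace $E_P\subseteq\mathbb R^N$ spanned by the translations of $P$. Let
$\lambda_P$ be $h_P$ followed by the orthogonal projection to $E_P^\perp$.

We shall use the following consequence of a theorem of Caprace \cite[Theorem D]{C}. If a chain of nested
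half-spaces is long enough, and its first and last roots satisfy $|(\alpha,\alpha')|<3$, then all its
reflections lie in one affine subgroup.

\begin{lem}\label{affine}
There are constants $b$ and $R$ such that, for every affine $P$:
\begin{itemize}
\item[(i)] a wall that is not a wall of $P\times P^\perp$ crosses at most $b$ walls of $P$;
\item[(ii)] $|\lambda_P|\le R$ on $Y\setminus Y_P$, and on $Y_{P'}$ for every affine $P'\ne P$ that does not
commute with $P$.
\end{itemize}
\end{lem}

\begin{proof}
(i) We may take $P=W_\Theta$. Let $\delta$ be its positive null vector. For a simple root $\alpha_s$ we have
$(\alpha_s,\delta)\le0$, with equality exactly when $s\in\Theta\cup\Theta^\perp$. So the root $\beta$ of the
given wall has $(\beta,\delta)\ne0$. Up to sign, the roots of a parallel class have the form $\alpha+t\delta$.
They have distinct products with $\beta$, and only finitely many values are possible for crossing walls.

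(ii) If $y\notin Y_P$, its gate in $Y_P$ has the same $h_P$ and is adjacent to a wall as in (i). The carrier of
this wall meets $W$, and $h_P$ varies on it by at most $b$. The walls of $P$ that cross $Y_{P'}$ are those of
$P\cap(P'\times P'^\perp)$. This is a proper parabolic subgroup of $P$, so it is finite and has at most one
wall in each parallel class. As $Y_{P'}$ meets $W$, the claim follows.
\end{proof}

\begin{lem}\label{near}
A subset of $Y$ on which all the $\lambda_P$ are uniformly bounded lies within bounded distance of $W$.
\end{lem}

\begin{proof}
Let $y$ belong to the subset, and let $x\in W$ be nearest to $y$. Write $d_P$ for the number of walls of $P$
separating two points. We first bound $d_P(x,y)$. Since $\lambda_P(y)$ is bounded, there is $x'\in W\cap Y_P$
with $d_P(x',y)\le R_1$ that is not separated from $x$ by any wall of $P^\perp$. Suppose $d_P(x,y)>b$. A wall
$\omega$ that separates $x$ from $x'$ and is not a wall of $P$ separates $x$ from $Y_P$. By \ref{affine}(i) it
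is disjoint from some wall of $P$ separating $x$ from $y$, so $\omega$ also separates $x$ from $y$. Thus
$d(x',y)\le d(x,y)-d_P(x,y)+R_1$. By the choice of $x$, we conclude that $d_P(x,y)\le\max(b,R_1)$ for all $P$.

Let $\beta$ be a wall separating $x$ from $y$, with reflection $r$; we use the same letters for walls and their
roots. There is a geodesic of $W$ from $x$ to $rx$ that is reversed by $r$. Let $(w,rw)$ be its middle edge. Let
$\alpha_1,\dots,\alpha_k$ be pairwise disjoint walls that separate $x$ from $w$ and cross $\beta$, listed
starting from $x$. Then $\alpha_1$ crosses $r\alpha_k$. Indeed, three of the quadrants contain $x$, $w$ and $rx$,
and the fourth contains any edge of $W$ dual to $\beta$ on the same side of $\alpha_1$ as $x$. Hence
$$|(\alpha_1,\alpha_k)|\le|(\alpha_1,r\alpha_k)|+2|(\alpha_1,\beta)(\alpha_k,\beta)|<3.$$
If $k$ is large, Caprace's theorem shows that the $\alpha_i$ are walls of an affine $P$. By \ref{affine}(i), and
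since $r\alpha_1\ne\alpha_1$, so is $\beta$. The walls of $P$ parallel to $\beta$ that lie between $x$ and $\beta$
separate $x$ from $y$, so their number is bounded. By Euclidean geometry $d_P(x,rx)$ is then bounded, and so is
$k\le d_P(x,rx)$.

Since $Y$ is finite dimensional, the number of walls that separate $x$ from $w$ and cross $\beta$ is therefore at
most some constant $R_2$. The other walls separating $x$ from $w$ are those that separate $x$ from $\beta$, and
they separate $x$ from $y$. As $d(w,y)\ge d(x,y)$, there are at most $R_2$ of them. So chains of disjoint walls
between $x$ and $y$ have length at most $R_2+1$, and $d(x,y)$ is bounded.
\end{proof}

\begin{thm}\label{coxeter}
Every finitely generated Coxeter group $W$ is a retract of a virtually compact special group. Hence $W$ has
property {\rm(C)} and is hereditarily conjugacy separable.
\end{thm}

\begin{proof}
Let $M_P=n(\zz^N\cap E_P^\perp)$ act on $Y_P$ by translating the factor $\zz^N$. Labels and orientations are
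periodic along each parallel class, because $W_0\cap P$ has finite index in $P$. So for sufficiently divisible $n$
these translations preserve them, and are given by elements of $A$. Thus $M_P\le A$. If $P$ and $P'$ commute, then
$M_P$ preserves $h_{P'}$ on $Y_P$. Also $M_P$ and $M_{P'}$ preserve the non-empty set $Y_P\cap Y_{P'}$ and commute
on it, so they commute in $A$. Let $J$ be the graph product of the groups $M_P$, in which $M_P$ and $M_{P'}$ commute
when $P$ and $P'$ do. The definition of $M_P$ does not depend on the coordinates, so $W$ acts on $J$. Clearly $W$ is
a retract of $J\rtimes W$. It remains to show that the natural map $\theta:J\rtimes W_0\to A$ is injective with
convex image.

An element of $A$ cannot take a wall to one that crosses it. Nor can it reverse a chain of walls, since wall
stabilizers are closed under taking roots. So the normalizer of $P$ in $W_0$ acts on $\zz^N$ by translations. These
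preserve $h_P(W)$, so they lie in $E_P$ and preserve $\lambda_P$. We can therefore choose the maps $\lambda_P$, and
bounded sets $\Phi_P$ of representatives for $E_P^\perp/M_P$, in a $W_0$-equivariant way. For large $n$ we can arrange
that $\Phi_P$ contains the closed ball of radius $R+2$ about $0$.

For $y\in Y$ define $\mu_P(y)\in M_P$ by $\lambda_P(y)\in\mu_P(y)+\Phi_P$. By \ref{affine}(ii), if $\mu_P(y)$ is
non-trivial then $y$ and all its neighbours in $Y$ lie in $Y_P$. For the same reason, the groups $P$ with $\mu_P(y)$
non-trivial commute. Put
$$\mu(y)=\prod_P\mu_P(y)\in J,\qquad\iota(y)=\big(\mu(y),\,\theta(\mu(y))^{-1}y\big).$$
Let $y\in Y_P$ and $m\in M_P$. Passing from $y$ to $my$ changes $\mu_P$ by $m$. It does not change any other
$\mu_{P'}$: either $P'$ commutes with $P$, or $\mu_{P'}$ is trivial on $Y_P$. Thus
\begin{equation}\label{iota}
\iota(my)=m\iota(y)\qquad\text{for }y\in Y_P,\ m\in M_P,
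\end{equation}
where $J$ acts on the first coordinate. In particular $\iota$ maps $Y$ to $J\times Y_0$, where
$Y_0=\{y\in Y:\mu(y)=1\}$.

Let $\Delta$ be the graph on $J\times Y_0$ whose edges are the $J$-translates of the images of the edges of $Y$. By
(\ref{iota}) the connected graph $\iota(Y)$ meets its translates by all $M_P$, so $\Delta$ is connected. An edge $e$ of
$Y$ at $y$ lies in $Y_P$ whenever $\mu_P(y)$ is non-trivial, so (\ref{iota}) gives
$\mu(y)^{-1}\iota(e)=\iota(\theta(\mu(y))^{-1}e)$. Hence the edges of $\Delta$ at $(1,y_0)$ are exactly the images of the
edges of $Y$ at $y_0$. Since $Y$ is convex, the map $(j,y)\mapsto\theta(j)y$ satisfies the hypotheses of Lemma
\ref{local}. So it embeds $\Delta$ as a convex set. It is $\theta$-equivariant for the free action of $J\rtimes W_0$ on
$\Delta$. By Lemma \ref{near}, $Y_0$ is $W_0$-finite, so this action has finitely many orbits.
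\end{proof}

\begin{cor}
Let $G$ be a virtually compact special group or a finitely generated Coxeter group. For instance, $G$ may be any group
commensurable with a lattice in $PGL_2(\mathbb C)$ or with a finitely generated right-angled Artin group. Then:
\begin{itemize}
\item[(i)] finite subgroups of $G$ that are conjugate in $\wh G$ are conjugate in $G$;
\item[(ii)] $C_{\wh G}(Q)=\ol{C_G(Q)}$ for every finitely generated $Q\le G$;
\item[(iii)] the conjugacy problem for finite tuples in $G$ is solvable.
\end{itemize}
\end{cor}

\begin{proof}
For (i) apply property (C) to a list of the elements of the subgroup. For (ii) apply it with $x_i=y_i$ generating $Q$.
Since $G$ is finitely presented, Mal'cev's argument gives (iii): search in parallel for a conjugator and for a finite
quotient in which there is none.
\end{proof}

\begin{rem}
Compactness cannot be replaced by finite generation in Theorem \ref{main}. A direct product of two free groups has
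finitely generated subgroups with unsolvable conjugacy problem \cite{Mil}, and these are not conjugacy separable. Our
proof does not cover finite extensions of arbitrary virtual retracts of right-angled Artin groups.
\end{rem}

\end{document}
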